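\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Zn}{\mathbb{Z}_n}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{The scaling window for P\'osa's conjecture in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The threshold for the $k$th power of a Hamilton cycle in $G_{n,p}$ is known to be $(1+o(1))(\ee/n)^{1/k}$.
For every $k\ge2$ we determine the location and width of the scaling window, as well as the limiting probability inside it.
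In particular, if $p=\sqrt{\ee/n}+\beta/(4n)+x\ee^{1/4}\sqrt\beta/(2n^{5/4})$, where $\beta=10.906\ldots$ is an explicit constant,
then the probability that $G_{n,p}$ contains the square of a Hamilton cycle tends to $\Phi(x)$, the standard normal distribution function at~$x$.
\end{abstract}

\maketitle

\section{Introduction}

The $k$th power of a graph joins any two vertices at distance at most $k$.
Koml\'os, S\'ark\"ozy and Szemer\'edi~\cite{KSS} proved that, for large $n$, minimum degree $kn/(k+1)$ forces the $k$th power of a Hamilton cycle.
This had been conjectured by P\'osa for $k=2$ and by Seymour in general.

K\"uhn and Osthus~\cite{KO} studied the corresponding question for the binomial random graph $G_{n,p}$.
They proved that $p\ge n^{-1/k+\eps}$ suffices with probability tending to one, and observed that for $k\ge3$ a theorem of Riordan~\cite{Rio} shows the threshold to be of order $n^{-1/k}$.
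For squares, the factor $n^\eps$ was reduced to a power of $\log n$ in~\cite{NS,FSST}, and to a constant by Kahn, Narayanan and Park~\cite{KNP}.
The sharp threshold $(1+o(1))(\ee/n)^{1/k}$ was then established by Makai, Pasch, Petrova and Schiller~\cite{MPPS} for $k\ge4$ and by Zhukovskii~\cite{Zh} for all $k\ge2$.
To our knowledge these are the most precise results to date. They do not describe what happens when $p\sim(\ee/n)^{1/k}$.

We determine the probability in this remaining range up to an additive $o(1)$. Let $\Phi$ be the standard normal distribution function and put
$$
\beta:=8+\frac6{\ee}+\frac4{\ee^2}+\frac2{\ee^2(\ee-1)}=10.906\ldots.
$$

\begin{theorem}\label{thm:square}
Fix $x\in\mathbb R$ and let
$$
p=\sqrt{\frac{\ee}{n}}+\frac{\beta}{4n}+\frac{\ee^{1/4}\sqrt\beta}{2}\cdot\frac{x}{n^{5/4}}.
$$
Then the probability that $G_{n,p}$ contains the square of a Hamilton cycle tends to $\Phi(x)$.
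\end{theorem}

Here the expected number of copies is $\exp(\Theta(\sqrt n))$. So the window lies well above the first moment threshold.
The reason is that a planted copy creates a detectable surplus of edges, triangles and longer squared paths. These account for the terms of~$\beta$.

For $k\ge3$ a second effect appears. Swapping two consecutive vertices of the cycle needs only two new edges, and $np^2\to\infty$.
So the copies occur in large groups, which delays their appearance further. Our main result accounts for both effects.
Put $\beta_2:=\beta$ and $\beta_k:=2k^2$ for $k\ge3$.

\begin{theorem}\label{thm:main}
For every $k\ge2$ there is a polynomial $\psi_k$ of degree less than $k$ with the following property.
Suppose that $x\in\mathbb R$ is fixed, that $np^k\to\ee$ and that
\begin{equation}\label{eq:window}
\log\big(n!\,p^{kn}\big)-n\psi_k(p)=\frac{\beta_k}{2p}+(x+o(1))\sqrt{\frac{\beta_k}{p}}.
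\end{equation}
Then the probability that $G_{n,p}$ contains the $k$th power of a Hamilton cycle tends to $\Phi(x)$.
Moreover, $\psi_2=0$ and $\psi_k(p)=p^2/2+O(p^3)$ for $k\ge3$.
\end{theorem}

The coefficients of $\psi_k$ are rational and are given by a finite computation (see Proposition~\ref{prop:psi}).
The window has width of order $n^{-1-1/(2k)}$. For instance, $\psi_3(p)=p^2/2$, so for cubes the limit is $\Phi(x)$ at
$$
p=(\ee/n)^{1/3}+\frac{\ee+18}{6n}+\sqrt2\,\ee^{1/6}x\,n^{-7/6}.
$$
For squares we also obtain the limit law of the hitting time.

\begin{corollary}\label{cor:hit}
Add the edges of $K_n$ in a uniformly random order, and let $M_n$ be the number of edges when the square of a Hamilton cycle first appears. Then
$$
\frac{M_n-\big(\sqrt{\ee/n}+\beta/(4n)\big)\binom n2}{\frac14\ee^{1/4}\sqrt{\beta-8}\;n^{3/4}}
$$
converges in distribution to a standard normal variable.
\end{corollary}

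For $k\ge3$ the window in $G_{n,p}$ is caused by the fluctuation of the number of edges. The hitting time is then concentrated on a finer scale, and we do not determine its limit law.

Let us mention some related work. For $k=1$ the limiting probability is due to Koml\'os and Szemer\'edi~\cite{KS}. In that case the obstruction is a vertex of small degree.
Perkins~\cite{Per} discusses the general problem of locating thresholds and bounding their windows when no such obstruction is available.
The closest results to ours concern non-linear Hamilton cycles in random hypergraphs.
Narayanan and Schacht~\cite{NSch} found their sharp threshold, and Chin~\cite{Chin} showed that they appear as soon as their expected number tends to infinity.
Theorem~\ref{thm:main} shows that the analogue of Chin's result fails for every $k\ge2$.

The proof in~\cite{KO} uses absorption, while those in~\cite{KNP,Zh} use fragmentation. We use a second moment argument in which the copies have weights of both signs.
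It builds on small subgraph conditioning~\cite{RW} and on Janson's expansions in signed subgraph counts~\cite{Jan} (see also~\cite{WM}).
The idea of dividing the number of copies by the exponential of such counts appears in~\cite{ALS,Chin}, where the exponent has bounded variance.
For squares its variance has order $\sqrt n$. We deal with this by carrying out the division on generating polynomials rather than on random variables.

Section~\ref{sec:weights} introduces the weights. Section~\ref{sec:main} gives an overview and deduces Theorem~\ref{thm:main} from four lemmas, which are proved in Sections~\ref{sec:cutoff}--\ref{sec:absent}.
Theorem~\ref{thm:square} and Corollary~\ref{cor:hit} are derived in Section~\ref{sec:derive}.

\section{Notation}

We fix $k\ge 2$ and assume that $n$ is large and $p$ is as in Theorem~\ref{thm:main}. Then $np^k=\ee+O(p)$. Put
$$
q:=1-p,\qquad r:=q/p,\qquad N:=\binom n2,\qquad L:=20\log n,\qquad D:=n/\log n.
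$$
The letters $C,c$ denote positive constants which may change between occurrences. We write $(n)_v:=n!/(n-v)!$ and use that $n^v/(n)_v\le\ee^{v^2/n}$ for $v\le n/2$.
Throughout, $\xi$ is a standard normal variable.

Graphs and multigraphs have their vertices in $\Zn$ and are identified with their edge sets. We write $|F|$ for the number of edges of $F$ and $v_F$ for the number of vertices they cover.
The simple graph underlying a multigraph $\alpha$ is $\supp\alpha$.
Let $G:=G_{n,p}$, let $H$ be the $k$th power of the standard cycle on $\Zn$, and let $P_\ell^2$ be the square of a path on $\ell$ vertices.
Distances refer to the standard cycle. Let $X$ be the number of permutations $\pi$ of $\Zn$ with $H\subseteq\pi G$.

We use power series $f=\sum_\alpha f_\alpha z^\alpha$ in variables $z_e$, one for each pair $e$, so that monomials are indexed by multigraphs.
The part of degree $j$ is $[f]_j$, and $[f]_{\le j}$ is defined similarly. We write $f\preceq g$ if $|f_\alpha|\le g_\alpha$ for all $\alpha$.
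A series is \emph{symmetric} if it is invariant under permutations of $\Zn$. Put
$$
\|f\|^2:=\sum_\alpha|f_\alpha|^2p^{-|\alpha|},
$$
with inner product $\langle\cdot,\cdot\rangle$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:product}
\|[f]_i[g]_j\|^2\le\binom{i+j}{i}\|[f]_i\|^2\|[g]_j\|^2.
\end{equation}
Call $f$ \emph{multiplicative} if every $f_\alpha$ is the product of $f_K$ over the components $K$ of $\alpha$.
Products of multiplicative series are multiplicative, and so is the exponential of a series supported on connected multigraphs. If $f$ is multiplicative, then
\begin{equation}\label{eq:mult}
\|[f]_{\le j}\|^2\le\exp\Big(\sum_{K\text{ connected},\ 1\le|K|\le j}|f_K|^2p^{-|K|}\Big).
\end{equation}

\section{Moves and signed weights}\label{sec:weights}

We begin with a rigidity property of $H$.

\begin{proposition}\label{prop:rigid}
Let $m\ge2k+2$ and let $x_1,\dots,x_m$ be distinct vertices with $x_ix_j\in H$ whenever $0<j-i\le k$. Then $x_1,\dots,x_m$ is a progression with difference $1$ or $-1$.
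\end{proposition}
\begin{proof}
Each set $\{x_i,\dots,x_{i+k}\}$ is a clique of $H$, and hence an interval. It is obtained from the previous one by a shift of $\pm1$.
The direction cannot change, as the $x_i$ are distinct. Every $x_i$ is dropped or added in some shift, and this determines its position.
\end{proof}

For a permutation $\tau$ of $\Zn$ write $\tau_i:=\tau(i)$, and call $B(\tau):=\tau H\setminus H$ its set of \emph{new edges}.
A \emph{move} is a permutation other than the identity which has fewer than $k$ new edges and whose support lies in an interval of at most $10k^2$ vertices.
Two moves are \emph{compatible} if the shortest intervals containing their supports are at distance more than $k$.
For a product $\tau$ of pairwise compatible moves, $B(\tau)$ is the disjoint union of their sets of new edges.
Given a graph $J$, let $Z(J)$ be the number of permutations $\tau$ which are such products and satisfy $B(\tau)\subseteq J$. We include the identity. Put
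$$
\kappa:=\ex[1/Z(G)].
$$

We will see that there are no moves if $k=2$. Let $R:=2$ if $k=2$ and $R:=12k^2$ otherwise. A \emph{chord} is a pair whose distance lies in $(k,R]$.
The function $Z$ is increasing and depends only on the chords of $J$. Each pair is a new edge of $O(1)$ moves, so
\begin{equation}\label{eq:lip}
Z(J\cup\{e\})\le CZ(J).
\end{equation}

\begin{proposition}\label{prop:psi}
There is a polynomial $\psi_k$ with rational coefficients and degree less than $k$ such that $\log\kappa=-n\psi_k(p)+O(1)$.
If $k=2$ then $Z=1$ and $\psi_2=0$. Otherwise $\psi_k(p)=p^2/2+O(p^3)$.
\end{proposition}
\begin{proof}
Let $a$ and $b$ be the first and last points not fixed by a move $\tau$. Then $\tau_{a-k}\tau_a$ and $\tau_b\tau_{b+k}$ are distinct new edges. So there are no moves if $k=2$.
Suppose that these are the only new edges. Considering the neighbours of $a-k+1$ shows that $\tau_a=a+1$ and $\tau_{a+1}=a$.
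If $a'$ were the next point not fixed, then $\tau_{a'}>a'$, while one of $\tau_{a'-k},\dots,\tau_{a'-1}$ is at most $a'-k$. This would give a third new edge.
So for $k\ge3$ the moves with two new edges are the $n$ transpositions of consecutive vertices. As a polynomial in $p$, therefore, $\kappa$ begins with $1-np^2/2$.

Call two chords close if they have endvertices at distance at most $2R$. A \emph{blob} is a non-empty set of chords which is connected under this relation.
Then $Z(J)$ is the product of $Z(A)$ over the maximal blobs $A\subseteq J$. Hence
$$
\kappa=q^{(R-k)n}\sum_{\mathcal A}\prod_{A\in\mathcal A}\frac{(p/q)^{|A|}}{Z(A)},
$$
where $\mathcal A$ runs over the families of blobs no two of which contain close chords.
At most $|A|C^m$ blobs of size $m$ are close to a given blob $A$. So for complex $p$ in a fixed disc around $0$, we have $\sum_{A'}|p/q|^{|A'|}\ee^{|A'|}\le|A|$, the sum being over the blobs close to $A$.
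This is the criterion of Koteck\'y and Preiss~\cite{KP}. It implies that on this disc $\log\kappa$ is analytic, is $O(n)$ and is given by the cluster expansion.
For $j<k$ the coefficient of $p^j$ involves only connected configurations of at most $j$ chords. By rotational symmetry it is $n$ times a rational number independent of $n$.
These numbers define $-\psi_k$, and Cauchy's estimate bounds the remainder by $O(np^k)=O(1)$.
\end{proof}

We now describe how polynomials give weights. Let $y_e:=\one[e\in G]/p-1$ and $y^F:=\prod_{e\in F}y_e$. The $y^F$ are orthogonal and $\ex(y^F)^2=r^{|F|}$.
Define a linear map $\Psi$ from polynomials to functions of $G$ by
$$
\Psi z^\alpha:=(-1)^{|\alpha|-|F|}y^F,\qquad\text{where }F=\supp\alpha.
$$
Write $\Psi g=\sum_F\hat g(F)y^F$. Since $\sum_{\supp\alpha=F}p^{|\alpha|}=r^{-|F|}$, we have
\begin{equation}\label{eq:contract}
|\hat g(F)|^2r^{|F|}\le\sum_{\supp\alpha=F}|g_\alpha|^2p^{-|\alpha|}.
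\end{equation}
Also $y_e=-1$ when $e\notin G$. So checking on monomials shows that
\begin{equation}\label{eq:ideal}
\Psi(fg)(G)=\sum_F\hat g(F)\,y^F\,(\Psi f)(G\setminus F).
\end{equation}

Let $\chi(G):=1/(\kappa Z(G))=\sum_B\hat\chi(B)y^B$. Let $\mu_\pi$ be the multilinear polynomial with
$$
(\Psi\mu_\pi)(G)=p^{-kn}\one[H\subseteq\pi G]\,\chi(\pi G).
$$
Thus the coefficient of $z^F$ in $\mu_\pi$ is $\hat\chi(\pi F\setminus H)$. Let $\mu$ be the average of $\mu_\pi$ over all $\pi$. Its constant term is $1$.
By~(\ref{eq:ideal}), \emph{for every polynomial $g$ the function $\Psi(\mu g)$ vanishes whenever $X=0$}.

Put $\omega(e):=1$ for $e\in H$, $\omega(e):=3p$ for chords and $\omega(e):=0$ otherwise. Let $\omega(F):=\prod_{e\in F}\omega(e)$.
Since $\chi(G)\le\chi(G\setminus B)$ and $\ex\chi(G\setminus B)\le q^{-|B|}$, we have $|\hat\chi(B)|\le(2p/q)^{|B|}$. Hence
\begin{equation}\label{eq:omega}
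|(\mu_\pi)_F|\le\omega(\pi F).
\end{equation}
For a connected graph $K$ define
$$
t(K):=n^{-v_K}\sum_\iota\one[\iota K\subseteq H]\qquad\text{and}\qquad w(K):=n^{-v_K}\sum_\iota\omega(\iota K),
$$
where $\iota$ runs over the injections $V(K)\to\Zn$. Extend $t$ and $w$ to all graphs by taking products over components, and let them be zero on multigraphs which are not simple.
Put $W:=\sum_Fw(F)z^F$. Then $[\mu]_j\preceq\ee^{4j^2/n}W$ for $j\le D$.

If $k=2$, let $\cT$ be the set of all copies of $P_\ell^2$ with $2\le\ell\le L$. If $k\ge3$, let $\cT$ be the set of all single edges. Put
$$
T:=\sum_{K\in\cT}t(K)z^K,\qquad\sigma:=\|T\|,\qquad u:=T/\sigma.
$$
For an edge, $t(K)=2k/n$, so the edges contribute $2k^2/p+O(1)$ to $\sigma^2$.
If $k=2$ and $3\le\ell\le L$, the copies of $P_\ell^2$ in $H$ are the graphs induced by the $n$ intervals of $\ell$ vertices.
So these graphs contribute $(1+O(\ell^2/n))A_\ell(np^2)^{2-\ell}/p$. Here $A_\ell$ is the number of automorphisms of $P_\ell^2$, so $A_3=6$, $A_4=4$ and $A_\ell=2$ for $\ell\ge5$.
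In all cases $\sigma^2=\beta_k/p+O(1)$. In particular $\sigma=\Theta(n^{1/(2k)})$, and~(\ref{eq:window}) becomes
\begin{equation}\label{eq:first}
\kappa\,n!\,p^{kn}=\exp\big(\sigma^2/2+x\sigma+o(\sigma)\big).
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The strategy is as follows. We apply the second moment method to $Y=\Psi(\mu g)$ for a suitable polynomial $g$.
In low degrees $\mu$ behaves like $\ee^{T}$ times a factor of bounded norm. We let $g$ cancel both factors, and include a further factor $f(u)$.
This makes the low degree part of $Y$ behave like a smooth version of the indicator of $\{\Psi u\ge-x'\}$, where $x'$ is slightly less than $x$.
The high degree part comes from pairs of nearly equal copies of $H$, and its second moment is about $\|g\|^2/(\kappa n!p^{kn})$.
The cutoff reduces $\|g\|^2$ to about $\exp(\sigma^2/2+x'\sigma)$, so this part is negligible by~(\ref{eq:first}).
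A first moment argument shows that copies are unlikely when $\Psi u$ is below $-x$.

Now fix $x'<x$ and $\eps>0$. The first lemma, proved in Section~\ref{sec:cutoff}, provides the cutoff.

\begin{lemma}\label{lem:cutoff}
There is a continuous function $\phi_0\colon\mathbb R\to[0,1]$ with $\ex\phi_0(\xi)\ge\Phi(x')-\eps$, and there are real functions $\phi=\phi_n$ tending uniformly to $\phi_0$, such that
\begin{itemize}
\item[(i)] $\phi(y)=\int\hat\phi(s)\ee^{\ii sy}\,ds$, where $|\hat\phi(s)|\le C\ee^{-\sqrt{|s|}}$ and $\hat\phi(s)=0$ for $|s|>\sigma\log^2n$;
\item[(ii)] $\ex[\phi(\xi)^2\ee^{-\sigma\xi}]\le\ee^{x'\sigma+o(\sigma)}$.
\end{itemize}
\end{lemma}

Let $f$ be the Bargmann transform of $\phi$, that is,
$$
f(y):=\ex\big[\phi(\xi)\ee^{y\xi-y^2/2}\big]=\int\hat\phi(s)\ee^{\ii sy-s^2/2}\,ds.
$$
Parseval's identity for Hermite polynomials gives $\sum_if^{(i)}(0)^2/i!=\ex\phi(\xi)^2$.
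The function $h(y):=\ee^{-\sigma y}f(y)$ is the transform of $\phi(y+\sigma)\ee^{-\sigma y-\sigma^2/2}$. So
\begin{equation}\label{eq:h}
\sum_i\frac{h^{(i)}(0)^2}{i!}=\ee^{\sigma^2/2}\,\ex\big[\phi(\xi)^2\ee^{-\sigma\xi}\big]\le\ee^{\sigma^2/2+x'\sigma+o(\sigma)}.
\end{equation}
Put $D_0:=\sigma^2\log^5n$ and $g_1:=[h(u)]_{\le D_0}$. The next lemma is proved in Section~\ref{sec:low}.

\begin{lemma}\label{lem:low}
Every infinite set of values of $n$ has an infinite subset along which the following holds.
There are real symmetric polynomials $g_2$ with constant term $1$, bounded degree and bounded norm such that
$$
\|[\mu g_1g_2]_{\le D}\|^2\le(1+\eps)\,\ex\phi_0(\xi)^2+o(1).
$$
\end{lemma}

Let $g:=g_1g_2$ and $Y:=\Psi(\mu g)=\sum_F\hat Y(F)y^F$. The remaining two lemmas are proved in Sections~\ref{sec:high} and~\ref{sec:absent}.

\begin{lemma}\label{lem:high}
We have $\sum_{|F|>D/2}\hat Y(F)^2r^{|F|}=o(1)$.
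\end{lemma}

\begin{lemma}\label{lem:absent}
We have $\pr(X>0)\le\Phi(x)+o(1)$.
\end{lemma}

The polynomial $\mu$ is multilinear and $g$ has degree $o(D)$. So every monomial $z^\alpha$ of $\mu g$ with $|\supp\alpha|\le D/2$ has degree at most $D$.
Thus~(\ref{eq:contract}) and Lemmas~\ref{lem:low} and~\ref{lem:high} give $\ex Y^2\le(1+\eps)\ex\phi_0(\xi)^2+o(1)$.
Moreover, $\ex Y=f(0)=\ex\phi_0(\xi)+o(1)$. Since $Y=0$ whenever $X=0$, and since $\phi_0^2\le\phi_0$, the Cauchy--Schwarz inequality yields
$$
\pr(X>0)\ge\frac{(\ex Y)^2}{\ex Y^2}\ge\frac{\Phi(x')-\eps}{1+\eps}-o(1)
$$
along the subset in Lemma~\ref{lem:low}. As $x'<x$ and $\eps>0$ were arbitrary, $\liminf\pr(X>0)\ge\Phi(x)$. Together with Lemma~\ref{lem:absent} this proves the theorem. \qed

\section{Finding a cutoff function: Proof of Lemma~\ref{lem:cutoff}}\label{sec:cutoff}

We use the classical device of multiplying characteristic functions of uniform variables.
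Let $U_1,U_2,\dots$ be independent and uniform on $[-1,1]$. Let $\phi_0$ be the convolution of the indicator of a bounded interval with the density of $c\sum_mm^{-3/2}U_m$.
For a suitable interval and small $c$, it is supported on $[-x',\infty)$ and satisfies $\ex\phi_0(\xi)\ge\Phi(x')-\eps$.
Its Fourier transform is $O(\exp(-c'|s|^{2/3}))$ for some $c'>0$.

Put $b_m:=2^m\sigma^{-1/2}$, and let $m^*$ be minimal with $b_{m^*}\ge\sigma$. Define
$$
\nu_0(y):=\prod_{m=0}^{m^*}\Big(\frac{\sin(y/b_m)}{y/b_m}\Big)^{2\lceil4\sigma b_m\rceil}.
$$
This is the characteristic function of a symmetric variable bounded by some $S=O(\sigma\log\sigma)$.
So $\nu_0(y)\ge1/2$ for $|y|\le1/S$, and hence $\int\nu_0\ge1/S$. The probability density $\nu:=\nu_0/\int\nu_0$ has Fourier transform supported on $[-S,S]$.
If $3b_m\le y\le6b_m$, then the $m$th factor shows that the mass of $\nu$ outside $[-y,y]$ is at most
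$$
6Sb_m3^{-8\sigma b_m}\le\ee^{-6\sigma b_m}\le\ee^{-\sigma y}.
$$
So this bound holds whenever $3\sigma^{-1/2}\le y\le\sigma$.

Let $\phi:=\phi_0*\nu$. Then $\phi\to\phi_0$ uniformly and (i) holds.
For $y\ge-x'-\sigma$ the tail bound gives $\phi(y)^2\ee^{-\sigma y}\le\ee^{x'\sigma+3\sqrt\sigma}$.
For smaller $y$ we have $\phi(y)\le\ee^{-\sigma^2}$, so these values contribute at most $\ee^{-2\sigma^2}\ex\ee^{-\sigma\xi}=\ee^{-3\sigma^2/2}$ to the expectation in (ii). \qed

\section{Counting connected graphs}\label{sec:conn}

The estimates in this section will be inserted into~(\ref{eq:mult}). We will often use that $V^m\le m!\,\delta^{-m}\ee^{\delta V}$ and $\sum_{i\le m}\binom Vi\le\delta^{-m}\ee^{\delta V}$ for $0<\delta<1$.

\begin{lemma}\label{lem:single}
The sum of $w(K)^2p^{-|K|}\,2.5^{v_K}$ over all connected graphs $K$ with $1\le|K|\le D$ is $O(\sigma^2)$. The terms with $K\notin\cT$ contribute $O(1)$.
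If $k=2$, then $t(K)p^{-|K|}=O(p)$ for all these $K$.
\end{lemma}
\begin{proof}
Within an isomorphism type with $v$ vertices, the sum of $w(K)$ is $(n)_v/n^v$ times the sum of $\omega(K)$. So it suffices to bound
\begin{equation}\label{eq:pairs}
\sum_K\sum_\iota(2.5/n)^{v_K}\prod_{e\in K}\frac{\omega(e)\omega(\iota e)}{p}.
\end{equation}
In a non-zero term, $V(K)$ lies in an arc of length $o(n)$. List it in order as $x_1,\dots,x_v$.
Call $e\in K$ \emph{strong} if $e,\iota e\in H$, and let $kv-\delta$ be the number of strong edges.

We first count the possibilities for $V(K)$, $\iota$ and the strong edges. At most $\delta$ vertices send fewer than $k$ strong edges to the left.
Cut the list into blocks which start at these vertices. Each block is an interval in which all pairs at distance at most $k$ are strong.
By Proposition~\ref{prop:rigid}, there are $O(1)$ possibilities for $\iota$ on a block, up to rotation.
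There are also $O(1)$ possibilities for the gap before a block and for the strong edges going left from its first vertex.
Only $O(\delta)$ pairs at distance at most $R$ join different blocks. Specify which of them lie in $K$, and the differences of their images.
As $K$ is connected, this determines $\iota$ up to rotation. Including the choice of the cuts, there are at most $n^2\,1.01^vC^\delta$ possibilities.

Now sum over the other edges. A strong edge contributes $1/p$. There are at most $2\delta$ pairs $e$ such that exactly one of $e,\iota e$ lies in $H$, and each gives a factor of at most $1+3$.
The remaining pairs give at most $(1+9p)^{Rv}$. So the terms of~(\ref{eq:pairs}) with given $v$ and $\delta$ sum to at most
$$
n^2\big(2.6/(np^k)\big)^v(Cp)^\delta.
$$
Recall that $np^k\to\ee>2.6$. Considering $x_1$ and $x_2$ shows that $\delta\ge2k-1$. The terms with $\delta\ge2k$ sum to $O(n^2p^{2k})=O(1)$, and those with $\delta=2k-1$ sum to $O(1/p)$.
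If $\delta=2k-1$, then either $k\ge3$ and $v=2$, or $k=2$ and $K\cong P_v^2$. In the latter case the terms with $v>L$ sum to $o(1)$.

Finally let $k=2$ and fix $K$. We may assume that $K\subseteq H$. The above count gives at most $nC^\delta$ embeddings of $K$ into $H$, where $\delta=2v_K-|K|\ge3$.
Hence $t(K)p^{-|K|}\le n(np^2)^{-v_K}(Cp)^\delta=O(p)$.
\end{proof}

The coefficient of $z^\alpha$ in $W\ee^{\theta T}$ is
\begin{equation}\label{eq:decomp}
\sum_{m\ge0}\frac{\theta^m}{m!}\sum_{F+K_1+\dots+K_m=\alpha}w(F)\,t(K_1)\cdots t(K_m),
\end{equation}
where $K_1,\dots,K_m\in\cT$. The \emph{pieces} of a term are the $K_i$ and the components of $F$.
For connected $\alpha$ with $|\alpha|\le D$, let $Q^\theta_\alpha$ be the sum of the terms with at least two pieces. For all other $\alpha$ put $Q^\theta_\alpha:=0$.
Let $\rho:=1.01^{1/(2R)}$ and
$$
\Lambda(\alpha):=\prod_{y\in V(\alpha)}\max\Big\{1,\frac{\deg_\alpha(y)}{2R}\Big\}^{2R},\qquad
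\|f\|_*^2:=\sum_\alpha|f_\alpha|^2p^{-|\alpha|}\rho^{2|\alpha|}\Lambda(\alpha).
$$

\begin{lemma}\label{lem:glue}
If $1\le\theta\le\log^3n$, then $\|Q^\theta\|_*^2=O(\theta^4\sigma^4/n)$. The terms indexed by $\cT$ contribute $O(\theta^4\sigma^4/n^2)$.
\end{lemma}
\begin{proof}
Fix a connected $\alpha$ with $|\alpha|\le D$, and consider the following random walk on $\supp\alpha$. Start at a uniform vertex.
Repeatedly move to a uniform neighbour other than the two vertices which preceded the current one, and stop with probability $1/21$ after each step.
Let $\nu(K)$ be the probability that the walk stops after tracing a path whose square is $K$. Then $\sum_K\nu(K)\le1$.

Given a non-zero term of~(\ref{eq:decomp}), let $d_y$ be the number of pieces containing $y$, and let $V:=\sum_yd_y\le2D$. Note that $\deg_\alpha(y)\le2Rd_y$.
Consider a walk tracing $K_i$. If it has more than two steps then $k=2$, and each further step from a vertex with $d_y=1$ has at most two options. Hence
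$$
\prod_{i=1}^m\frac1{\nu(K_i)}\le(CV)^m\,2.1^V\prod_{y:\,d_y\ge2}(Cd_y)^{d_y}.
$$
Apply the Cauchy--Schwarz inequality to~(\ref{eq:decomp}) with the weights $2^{-m}\prod_i\nu(K_i)$, whose sum is at most $2$.
We have $V^m/m!\le C^m1.01^V$, $\rho^{2|\alpha|}\le1.01^V$ and $\Lambda(\alpha)\le\prod_yd_y^{2R}$.
Now sum over $\alpha$, order all the pieces and use $t\le w$. This gives
\begin{equation}\label{eq:gluesum}
\|Q^\theta\|_*^2\le\sum_{s\ge2}\frac{(C\theta^2)^s}{s!}\sum_{K_1,\dots,K_s}2.2^V\prod_{i=1}^sw(K_i)^2p^{-|K_i|}\prod_yC^{d_y-1}d_y^{\,d_y-2}.
\end{equation}
Here the $K_i$ are connected graphs with connected union and at most $D$ edges in total.

Fix the isomorphism types of the $K_i$, with orders $v_i$, and take their disjoint union on $V$ points. Map each of them into $\Zn$ by an independent uniform injection.
By Cayley's formula, the last product in~(\ref{eq:gluesum}) is the sum of $C^{|\mathcal F|}$ over the forests $\mathcal F$ on these $V$ points whose trees span exactly the fibres of the map.
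For a given forest, the probability that the map is constant on each tree is at most $n^{-|\mathcal F|}\ee^{V^2/n}$.
If the union is connected, then $s-1$ edges of $\mathcal F$ form a spanning tree on the pieces. By the weighted form of Cayley's formula, there are $V^{s-2}\prod_iv_i$ choices for these edges.
Summing over all other edges gives a factor of at most $(1+C/n)^{V^2}$.
So the expectation of the last product, restricted to connected unions, is at most
$$
(C/n)^{s-1}V^{s-2}\ee^{O(V^2/n)}\prod_iv_i\le s!\,C^sn^{1-s}\,1.1^V.
$$
Since $2.2\cdot1.1<2.5$, Lemma~\ref{lem:single} now bounds~(\ref{eq:gluesum}) by $n\sum_{s\ge2}(C\theta^2\sigma^2/n)^s=O(\theta^4\sigma^4/n)$.

No graph in $\cT$ has a cut vertex. So if $\alpha\in\cT$, then $\mathcal F$ has at least $s$ edges. This gives an additional factor $O(V^2/n)$, and $V^2$ can be absorbed as before.
\end{proof}

Applying~(\ref{eq:mult}) to $W\ee^{\theta T}$ with $z$ replaced by $\rho z$, we obtain
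\begin{equation}\label{eq:crude}
\|[W\ee^{\theta T}]_j\|\le\rho^{-j}\ee^{O(\theta^2\sigma^2)}\qquad(1\le\theta\le\log^3n,\ j\le D).
\end{equation}
We will also need that
\begin{equation}\label{eq:powers}
\sum_{|\alpha|\le D_0}(u^i)_\alpha^2\,p^{-|\alpha|}\Lambda(\alpha)\le i!\,\ee^{o(\sigma)}\qquad(i\le D_0).
\end{equation}
To see this for $i\ge1$, put $\theta:=\sqrt i/\sigma$ and note that $u^i\preceq i!\,i^{-i/2}\ee^{\theta T}$.
The coefficients of $\ee^{\theta T}$ at connected multigraphs with at most $D$ edges are bounded by those of $\theta T+Q^{\theta+1}$. Also $\Lambda$ is multiplicative over components and equals $1$ on $\cT$.
So the sum in~(\ref{eq:powers}) is at most $i!^2i^{-i}\exp(i+\log^{O(1)}n)$, as required.

\section{Bounding the low degrees: Proof of Lemma~\ref{lem:low}}\label{sec:low}

Put $U:=\mu\ee^{-T}$, so that $\mu h(u)=Uf(u)$. We first show that each component in $\cT$ causes cancellation in $U$.
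For $a\le D$ let $\eps_a:=12\sqrt{La/n}+Cp$, where $C$ is large. Note that $\eps_a=O(1)$. Let $M^a$ be the multiplicative series whose coefficients at connected $K$ are
$$
M^a_K:=\begin{cases}\eps_at(K)+Q^1_K&\text{if }K\in\cT,\\ w(K)+Q^1_K&\text{otherwise.}\end{cases}
$$

\begin{lemma}\label{lem:cancel}
For $a\le D$ we have $[U]_a\preceq\ee^{4a^2/n}M^a$.
\end{lemma}
\begin{proof}
Let $|\alpha|=a$. Expand $U_\alpha$ as in~(\ref{eq:decomp}), with $\theta=-1$ and with $\ex_\pi\hat\chi(\pi F\setminus H)$ in place of $w(F)$.
In a given term and for a given $\pi$, call a component $K\in\cT$ of $\alpha$ \emph{pure} if either it is a single piece coming from $\ee^{-T}$, or $K\subseteq F$ and $\pi K\subseteq H$.

Fix the set $I$ of pure components and the decomposition of the remaining components. Let $F_0$ be the part of $F$ in the latter.
We sum over the two options for each $K\in I$. Apart from the factors which $\ee^{-T}$ contributes to the remaining components, this gives
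\begin{equation}\label{eq:centred}
\ex_\pi\Big[\hat\chi(\pi F_0\setminus H)\,\one_{\mathcal E}\prod_{K\in I}\big(\one[\pi K\subseteq H]-t(K)\big)\Big].
\end{equation}
Here $\mathcal E$ is the event that no component of $\alpha$ contained in $F_0$ is pure. It depends only on the restriction of $\pi$ to $V(F_0)$.

At most $2a$ vertices occur in~(\ref{eq:centred}). Replace $\pi$ by a uniformly random map on these vertices, and insert the indicator that this map is injective.
This changes the expression by a factor of at most $\ee^{4a^2/n}$. Condition on an injective placement of $V(F_0)$.
For $K\in I$, integration against the corresponding factor is now integration against $t(K)(\nu_K-\nu_K')$.
Here $\nu_K$ is the uniform distribution on embeddings of $K$ into $H$, and $\nu'_K$ is the uniform distribution on all maps $V(K)\to\Zn$. Under both, each single vertex has a uniform image.

Take independent samples from all the $\nu_K$ and $\nu'_K$. We need to bound the expectation of the alternating sum of the indicator of injectivity over the $2^{|I|}$ ways of selecting one sample for each $K$.
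Say that $K$ \emph{collides} if one of its samples is not injective, or meets the image of $V(F_0)$ or a sample of another member of $I$.
The alternating sum vanishes unless every $K\in I$ collides. In that case there is a set $I'\subseteq I$ with $|I'|\ge|I|/2$ whose members all collide without the help of other members of $I'$.
(Take the larger colour class of a spanning tree in each component of the graph of mutual collisions.)
For fixed $I'$ these events are independent given the samples outside $I'$, and each has probability at most $8La/n$.
So if $8La\le n$, then the expectation has absolute value at most
$$
4^{|I|}(8La/n)^{|I|/2}\le\big(12\sqrt{La/n}\big)^{|I|}.
$$
If $8La>n$, this bound is trivial.

Finally, average over the placement of $F_0$, using~(\ref{eq:omega}). Each component $K$ of $F_0$ contributes at most $w(K)$.
If $K\in\cT$ is also a component of $\alpha$, then $\mathcal E$ reduces this to $w(K)-t(K)=O(p)t(K)$.
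Summing over $I$ and over the decompositions gives the lemma.
\end{proof}

\begin{lemma}\label{lem:tail}
For all $j\le D$ we have $\|[\mu g_1]_j\|\le C\exp(-cj^{1/4})$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cutoff}(i) we have
\begin{equation}\label{eq:gone}
g_1\preceq C\ee^{(1+\log^2n)T}.
\end{equation}
So for $j>D_0$, inequality~(\ref{eq:crude}) gives $\|[\mu g_1]_j\|\le\rho^{-j}\exp(4j^2/n+O(\sigma^2\log^4n))\le\ee^{-cj}$.

For $j\le D_0$ we have $[\mu g_1]_j=[Uf(u)]_j$. Let $|s|\le\sigma\log^2n$ and put $\theta:=|s|/\sigma$. By Lemma~\ref{lem:cancel},
\begin{equation}\label{eq:major}
[U]_a\,\ee^{\ii su}\preceq\ee^{4a^2/n}\rho^{-a}M^a(\rho z)\,\ee^{\theta T}.
\end{equation}
The series $M^a(\rho z)\ee^{\theta T}$ is multiplicative. With $\theta':=\theta+C$, its coefficient at a connected $K$ with $|K|\le D$ is at most
$$
\theta t(K)+\rho^{|K|}\big(\eps_at(K)+Q^{\theta'}_K\big)\quad\text{if }K\in\cT,\qquad\rho^{|K|}\big(w(K)+Q^{\theta'}_K\big)\quad\text{otherwise}.
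$$
Since $\sigma^4=O(n)$, we have $\eps_a\sigma=O(\sqrt{L(a+1)}/\sigma)$. So by Lemmas~\ref{lem:single} and~\ref{lem:glue}, the exponent in~(\ref{eq:mult}) is at most
$$
\Big(|s|+O\big(\sqrt{L(a+1)}/\sigma\big)\Big)^2+O(1+\theta^4)\le s^2+O\big(1+a/L+L^2\theta^2+\theta^4\big).
$$
Here we used that $\theta\sqrt{L(a+1)}\le(a+1)/L+L^2\theta^2$. Moreover, $L^2\theta^2+\theta^4=O(\theta^{1/4}\log^8n)=O(|s|^{1/4})$.
Summing~(\ref{eq:major}) over $a\le j$, we obtain
$$
\|[U\ee^{\ii su}]_j\|\le\exp\big(s^2/2+O(1+|s|^{1/4})\big).
$$
We can also replace $z$ by $\rho z$ in both factors of~(\ref{eq:major}). As $\|T(\rho z)\|=O(\sigma)$, the same calculation then gives
$$
\|[U\ee^{\ii su}]_j\|\le\exp\big(-cj+O(1+s^2)\big).
$$
Integrate against $|\hat\phi(s)|\ee^{-s^2/2}$. Use the second bound when $|s|$ is at most a small multiple of $\sqrt j$, and the first bound otherwise. The result follows.
\end{proof}

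It remains to find the limit in each fixed degree. For an isomorphism type $\alpha$, let $\zeta_\alpha$ be the sum of the monomials of its copies, scaled to have norm $1$. These polynomials are orthonormal.
If $\alpha$ is fixed and has $m_K$ components of type $K$, then
\begin{equation}\label{eq:wick}
\Big\|\prod_K\zeta_K^{m_K}-\Big(\prod_Km_K!\Big)^{1/2}\zeta_\alpha\Big\|=o(1),
\end{equation}
because overlapping copies cover fewer than $v_\alpha$ vertices.
Let the $\zeta_K^*$ be independent standard complex Gaussians, indexed by the connected types. Then~(\ref{eq:wick}) shows that $\|P(\zeta)\|^2\to\ex|P(\zeta^*)|^2$ for every fixed polynomial $P$ in these variables.

Let $W':=\sum_Ft(F)z^F$. Let $U'$ be the multiplicative series which agrees with $W'\ee^{-T}$ at connected $K\notin\cT$ and vanishes on $\cT$.
We claim that $\|[U-U']_j\|=o(1)$ for fixed $j$.
The multigraphs with a component in $\cT$ contribute $o(1)$ by Lemmas~\ref{lem:single},~\ref{lem:glue} and~\ref{lem:cancel}, since $\eps_j\sigma=o(1)$.
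For $F$ of bounded size, separating the event $\pi F\subseteq H$ from its complement gives $|\mu_F-t(F)|\le(1+O(1/n))w(F)-t(F)$. So for all other $\alpha$ of degree $j$,
$$
|U_\alpha-U'_\alpha|\le(1+O(1/n))(W\ee^T)_\alpha-(W'\ee^T)_\alpha.
$$
Both $W\ee^T$ and $W'\ee^T$ are multiplicative, and for connected $K\notin\cT$ their coefficients of $\zeta_K$ are bounded. It thus suffices to show that these coefficients differ by $o(1)$.
For $k=2$ they are equal. For $k\ge3$ we have $\|Q^1\|=o(1)$, so we only need to consider $w(K)-t(K)$, where $v:=v_K\ge3$.
If this is non-zero, let $b$ be the least positive number of chords in an image $\iota K$ with $\omega(\iota K)>0$. Then $w(K)-t(K)=O(p^bn^{1-v})$ and $|K|\le kv-2k+b$.
So this type contributes $O(n^{2-v}p^{2b-|K|})=O(p^b)$ to the squared norm. This proves the claim.

Pass to a subsequence along which, for every connected type $K$, the coefficient of $\zeta_K$ in $U'$ tends to a limit $s_K$. By Lemmas~\ref{lem:single} and~\ref{lem:glue}, $\sum_Ks_K^2<\infty$.
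The coefficient of $\zeta_K$ in $u$ tends to some $u_K$, and the calculation of $\sigma$ shows that $\sum_Ku_K^2=1$.
Put $\eta:=\sum_Ks_K\zeta_K^*$ and $u^*:=\sum_Ku_K\zeta_K^*$. These are independent, since they involve disjoint sets of types.

If $\eta'$ is a finite partial sum of $\eta$, then $\ex|\ee^{\eta-\eta'}|^2$ is the exponential of the sum of the omitted $s_K^2$.
So by taking a Taylor polynomial of $\ee^{-\eta'}$ we find a fixed real polynomial $P$ with $P(0)=1$ and $\ex|\ee^\eta P(\zeta^*)|^2\le1+\eps$. Let $g_2:=P(\zeta)$.

Let $f_0$ be the Bargmann transform of $\phi_0$, and give $\zeta_K^*$ degree $|K|$. By the claim and~(\ref{eq:wick}), for fixed $j$ we have
$$
\|[\mu g_1g_2]_j\|^2\to\ex\big|[\ee^\eta P(\zeta^*)f_0(u^*)]_j\big|^2.
$$
Lemma~\ref{lem:tail} and~(\ref{eq:product}) bound the left-hand side, for all $j\le D$, by a summable sequence independent of $n$. Therefore
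$$
\|[\mu g_1g_2]_{\le D}\|^2\to\ex|\ee^\eta P(\zeta^*)|^2\cdot\ex|f_0(u^*)|^2\le(1+\eps)\,\ex\phi_0(\xi)^2.
$$
This proves Lemma~\ref{lem:low}. \qed

\section{Bounding the high degrees: Proof of Lemma~\ref{lem:high}}\label{sec:high}

Let $Y_\pi:=\Psi(\mu_\pi g)$. The sum to be bounded is the average over all $\pi,\pi'$ of
$$
\Sigma(\pi,\pi'):=\sum_{|F|>D/2}\hat Y_\pi(F)\hat Y_{\pi'}(F)r^{|F|}.
$$
Put $\tau:=\pi\pi'^{-1}$. Call $\tau$, and the pair $\pi,\pi'$, \emph{near} if $|B(\tau)|\le D$ and \emph{far} otherwise.

\subsection{Counting permutations}
For $i\in\Zn$ let $m_i$ be the number of new edges among $\tau_{i-1}\tau_i,\dots,\tau_{i-k}\tau_i$. We distinguish three types of index.
The index $i$ is \emph{plain} if $m_i=0$. It is a \emph{jump} if $\tau_i$ has distance more than $2R$ from each of $\tau_{i-1},\dots,\tau_{i-R}$. Otherwise it is \emph{irregular}.
A jump has $m_i=k$ and cannot be followed by a plain index.

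\begin{lemma}\label{lem:types}
Suppose that the types of all indices are given, with $j$ jumps and $s$ irregular indices. Then there are at most $n^{O(1)}C^sj!$ possibilities for $\tau$.
\end{lemma}
\begin{proof}
For each $i\in\{R+1,\dots,n\}$ which is not a jump, specify some $i'\in[i-R,i-1]$ with $\tau_{i'}$ at distance at most $2R$ from $\tau_i$, together with $\tau_i-\tau_{i'}$.
For plain $i$ we take $i'=i-1$. By Proposition~\ref{prop:rigid} there are $O(1)$ possibilities for each run of plain indices, and so $C^{s+1}$ in total.
This splits the indices into at most $j+R$ groups, on each of which $\tau$ is known up to rotation.
Next specify the indices mapped to $1,\dots,2R$, which places their groups. Every other group is mapped into $\{2R+1,\dots,n\}$ without wrapping around.
Given the order of their leftmost elements, each must in turn start at the first vertex not yet covered.
\end{proof}

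Suppose that $\tau$ is near. Link two non-plain indices if their distance is at most $10k$, and call the resulting components \emph{clusters}.
The \emph{weight} of a cluster is the sum of its $m_i$. Call $\tau$ \emph{reduced} if all its clusters have weight at least $k$.

\begin{lemma}\label{lem:near}
\begin{itemize}
\item[(i)] The number of near $\tau$ with $B(\tau)\subseteq G$ is at most $Z(G)$ times the number of reduced near $\tau$ with $B(\tau)\subseteq G$.
\item[(ii)] For every constant $A$, the sum of $(Ap)^{|B(\tau)|}$ over all reduced near $\tau$ is $n^{O(1)}$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Consider a cluster of weight less than $k$, with first index $a$ and last index $b$. By Proposition~\ref{prop:rigid}, the $10k$ indices on either side are mapped to progressions.
By symmetry we may assume that $\tau_i=i$ for $a-10k\le i<a$. Let $S$ be the image of $[a-10k,b+10k]$.
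Each $\tau_i$ with $a\le i\le b+10k$ is adjacent in $H$ to one of its $k$ predecessors. So $S$ lies in a short arc, and $\tau_a,\dots,\tau_b$ lie between the two progressions.

For $1\le d\le k$, let $n_d$ be the number of maximal progressions with difference $d$ in $S$. Then $n_d\ge d$, and $H[S]$ has $\sum_d(|S|-n_d)$ edges.
On the other hand, it has more than $k|S|-\binom{k+1}2-k$ edges. So $n_d=d$ for some $d$. Hence $S$ contains every vertex between the two progressions.
As $\tau_b\tau_{b+1}\in H$, it follows that $\tau$ permutes $[a,b]$ and fixes $b+1,\dots,b+10k$.

So the cluster comes from a move. Undoing this move removes the new edges of the cluster and leaves the others unchanged.
Different clusters give compatible moves. Thus $\tau=\tau'\tau''$, where $\tau'$ is counted by $Z(G)$, $\tau''$ is reduced and $B(\tau'')\subseteq B(\tau)$.

(ii) Given its first index, a cluster of weight $m$ has at most $C^m$ possible sequences of types and values $m_i$.
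Its last index is irregular, so $m>kj'$ if it contains $j'$ jumps.
Suppose that there are $s_0$ clusters without jumps, $s_1$ clusters with jumps, and $j\le D$ jumps in total.
There are at most $n^{s_0+s_1}/(s_0!s_1!)$ choices for the first indices, and $j!\le s_1!D^{j-s_1}$. By Lemma~\ref{lem:types} the sum is at most
$$
n^{O(1)}\exp\Big(n\sum_{m\ge k}(Cp)^m\Big)\sum_{s_1\ge0}\Big(n\sum_{j'\ge1}\sum_{m>kj'}D^{j'-1}(Cp)^m\Big)^{s_1}.
$$
The first bracket is $O(1)$. The second is $O(p)$, since $Dp^k=o(1)$.
\end{proof}

\subsection{Far pairs}
Let $\tilde\omega(e):=\max\{\omega(e),n^{-2}\}$, extended to graphs by taking products.
By~(\ref{eq:crude}) and~(\ref{eq:gone}), the polynomial $g$ has $n^{O(D_0)}$ terms, each with a coefficient of size at most $n^{O(D_0)}$. Its degree is $O(D_0)$. So~(\ref{eq:omega}) gives
\begin{equation}\label{eq:Ypi}
|\hat Y_\pi(F)|\le n^{O(D_0)}\tilde\omega(\pi F)=\ee^{o(D)}\tilde\omega(\pi F).
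\end{equation}
Suppose that $\tau$ has $j$ jumps and $s$ irregular indices, and let $a:=|H\cap\tau H|$. Then
$$
kj+s\le kn-a\le k(j+s).
$$
Call $e$ \emph{mixed} if one of $e,\tau^{-1}e$ is an edge of $H$ and the other is a chord.
By Proposition~\ref{prop:rigid}, the indices of a mixed pair are within bounded distance of an irregular index. So there are $O(s)$ mixed pairs.
The quantity $r\tilde\omega(e)\tilde\omega(\tau^{-1}e)$ equals $r$ on $H\cap\tau H$ and is at most $3$ on mixed pairs. Its sum over all other pairs is $O(np)=o(D)$.
A graph with more than $D/2$ edges has at least $D/2-a$ edges outside $H\cap\tau H$. Doubling the weights of these edges, we get
$$
|\Sigma(\pi,\pi')|\le\ee^{o(D)}p^{-a}C^s\,2^{-\max\{D/2-a,0\}}.
$$

The types are determined by the irregular indices and the first index of each run of jumps. So for given $s$ there are at most $\ee^{2np^{1/3}}p^{-2(s+1)/3}$ possibilities for them.
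Stirling's formula and $np^k=\ee+O(p)$ give $j!p^{kj}/(n!p^{kn})\le(j/n)^j\ee^{o(D)}$.
By Lemma~\ref{lem:types}, the pairs with given $j$ and $s$ therefore contribute at most
$$
\ee^{o(D)}\,(Cp^{1/3})^s\,(j/n)^j\,2^{-\max\{D/2-k(n-j),0\}}
$$
to the average. For far pairs we have $j+s>D/k$. If $s\ge D/(2k)$, then the second factor is at most $\ee^{-cD}$.
If $D/(2k)\le j\le n-D/(4k)$, then $(j/n)^j\le\ee^{-j(n-j)/n}\le\ee^{-cD}$. If $j>n-D/(4k)$, then the last factor is at most $2^{-D/4}$.
So the far pairs contribute $o(1)$.

\subsection{Near pairs}
By~(\ref{eq:Ypi}), $\Sigma(\pi,\pi')$ differs from $\ex[Y_\pi Y_{\pi'}]$ by at most $n^{O(D)}$.
By Lemma~\ref{lem:types} there are $n^{O(D)}$ near permutations, and $n^{O(D)}/n!=o(1)$. So we may work with $\ex[Y_\pi Y_{\pi'}]$ instead.
By~(\ref{eq:ideal}) and the symmetry of $g$, we have $Y_\pi(G)=p^{-kn}\one[H\subseteq\pi G]\,S(\pi G)$, where
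$$
S(G):=\sum_{F\cap H=\emptyset}\hat g(F)\,y^F\chi(G\setminus F).
$$
Note that $S$ does not depend on the pairs in $H$. We bound $|Y_\pi Y_{\pi'}|$ by $(Y_\pi^2+Y_{\pi'}^2)/2$ on the event that both copies of $H$ are present, and apply Lemma~\ref{lem:near}(i).
The near pairs then contribute at most
\begin{equation}\label{eq:nearsum}
\frac1{n!p^{kn}}\sum_{\tau\text{ reduced, near}}\ex\big[S(G)^2Z(G)\one[B(\tau)\subseteq G]\big].
\end{equation}

Fix $B=B(\tau)$. Let $b_e:=1/p$ for $e\in B$, let $b_e:=Cnp$ for all other chords, and let $b_e:=1$ otherwise. For a polynomial $P$ put
$$
\|P\|_B^2:=\sum_\alpha P_\alpha^2\,p^{-|\alpha|}\prod_{e\in\supp\alpha}b_e.
$$
We claim that
\begin{equation}\label{eq:SZ}
\ex\big[S(G)^2Z(G)\one[B\subseteq G]\big]\le C\kappa^{-1}(Cp)^{|B|}\|g\|_B^2.
\end{equation}
Expand $S^2$ as a sum over $F,F'$. A term has expectation zero unless $F$ and $F'$ agree on the pairs which are neither chords nor in $B$.
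Let $J$ consist of $B$ and the chords in $F\cup F'$. By~(\ref{eq:lip}),
$$
\chi(G\setminus F)\chi(G\setminus F')Z(G)\le\kappa^{-2}C^{|J|}/Z(G\setminus J).
$$
The right-hand side is independent of the pairs in $J$ and has mean at most $\kappa^{-1}(C/q)^{|J|}$. Also $\ex|y_e|\le2$.
So the left-hand side of~(\ref{eq:SZ}) is at most $\kappa^{-1}$ times a quadratic form in the $|\hat g(F)|$, whose matrix is a tensor product over the pairs $e\notin H$. The factors are
$$
Cp\begin{pmatrix}1&r\\r&r^2\end{pmatrix}\ \text{for }e\in B,\qquad\begin{pmatrix}1&C\\C&Cr\end{pmatrix}\ \text{for other chords},\qquad\begin{pmatrix}1&0\\0&r\end{pmatrix}\ \text{otherwise}.
$$
All of them are positive semidefinite. In the semidefinite order, the first is at most $2Cp\operatorname{diag}(1,r^2)$ and the second is at most $\operatorname{diag}(1+1/n,Cr+C^2n)$.
As there are $O(n)$ chords,~(\ref{eq:SZ}) now follows from~(\ref{eq:contract}).

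Next we show that
\begin{equation}\label{eq:uB}
\|[u^i]_{\le D_0}\|_B^2\le C^{|B|}\,i!\,\ee^{o(\sigma)}\qquad(i\le D_0).
\end{equation}
If $k\ge3$, then $u=\sqrt{p/N}\sum_ez_e$. So the left-hand side is at most $i!(\sum_eb_e/N)^i=i!(1+O(p))^i$, which suffices.

If $k=2$, there are no chords. As $u$ is symmetric, we may replace $\prod_{e\in F}b_e$, where $F=\supp\alpha$, by
$$
\ex_\pi\,p^{-|\pi F\cap B|}\le\sum_{B'\subseteq B}p^{-|B'|}\,\pr(B'\subseteq\pi F).
$$
Suppose that $B'$ has $v$ vertices and $m$ components. Since $B'\subseteq\tau H$ and $|B'|\le D$, it has maximum degree at most $4$ and at most $2(v-m)$ edges.
Map a rooted spanning forest of $B'$ into $F$ at random, sending each root to a uniform vertex of $\Zn$ and each child to a uniform neighbour of the image of its parent.
Every embedding of $B'$ arises with probability at least $1/(n^m4^v\Lambda(\alpha))$.
Hence $\pr(B'\subseteq\pi F)\le n^m4^v\Lambda(\alpha)/(n)_v$, while $p^{-|B'|}\le n^{v-m}$. So the sum over $B'$ is at most $C^{|B|}\Lambda(\alpha)$, and~(\ref{eq:uB}) follows from~(\ref{eq:powers}).

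Multiplication by $g_2$ increases $\|\cdot\|_B$ by a factor of at most $n^{O(1)}$. So~(\ref{eq:h}),~(\ref{eq:uB}) and the triangle inequality give
$$
\|g\|_B^2\le C^{|B|}\exp\big(\sigma^2/2+x'\sigma+o(\sigma)\big).
$$
By~(\ref{eq:SZ}), Lemma~\ref{lem:near}(ii) and~(\ref{eq:first}), the expression~(\ref{eq:nearsum}) is at most $\exp((x'-x)\sigma+o(\sigma))=o(1)$. This proves Lemma~\ref{lem:high}. \qed

\section{Ruling out copies: Proof of Lemma~\ref{lem:absent}}\label{sec:absent}

Fix $x''>x$. If $H\subseteq\pi G$, then $Z(\pi G)\le X$. So for every event $\mathcal E$ which is invariant under relabelling the vertices,
$$
\pr(X>0,\ \mathcal E)\le n!\,p^{kn}\,\ex\big[\one_{\mathcal E}/Z(G)\bigm|H\subseteq G\big].
$$
By~(\ref{eq:first}) it suffices to find such an event with $\pr(\mathcal E)\to1-\Phi(x'')$ and
\begin{equation}\label{eq:goal}
\ex\big[\one_{\mathcal E}/Z(G)\bigm|H\subseteq G\big]\le\kappa\exp\big(-\sigma^2/2-x''\sigma+o(\sigma)\big).
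\end{equation}

If $k\ge3$, let $\mathcal E$ be the event that $|G|\le Np-x''\sqrt{Np}$. Given $H\subseteq G$, it implies that at most $Np-x''\sqrt{Np}-kn$ of the $N-Rn$ pairs at distance more than $R$ are present.
This is independent of $Z(G)$. By Chernoff's bound it has probability at most $\exp(-(\sigma+x''+O(1/\sigma))^2/2)$. So~(\ref{eq:goal}) holds.

Now let $k=2$, so that $Z=\kappa=1$. We use the following two results.
\begin{itemize}
\item Fix finitely many connected graphs $K$ of distinct types, and suppose that $p\to0$ and $np^{|K'|/v_{K'}}\to\infty$ for all their non-empty subgraphs $K'$.
Then the $\Psi\zeta_K$ converge jointly to independent standard normal variables~\cite[Theorem~6.43]{JLR}.
\item (Janson's inequality~\cite[Theorem~2.14]{JLR}.) Let $S'$ be a positive multiple of a sum of indicators $\one[F_i\subseteq G]$.
Let $\Delta$ be the part of $\ex S'^2$ coming from the ordered pairs $(i,j)$ with $F_i\cap F_j\ne\emptyset$, including $i=j$.
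Then $\pr(S'\le\ex S'-b)\le\exp(-b^2/(2\Delta))$ for $0\le b\le\ex S'$.
\end{itemize}

Let $\ell:=\lceil n^{1/5}\rceil$ and $\lambda:=\ell/n$. Let $P,P'$ be independent uniformly random copies of $P_\ell^2$ in $K_n$, and put
$$
S:=p^{-(2\ell-3)}\,\pr_P(P\subseteq G)=\sum_F\pr(F\subseteq P)\,y^F.
$$
Let $\mathcal E$ be the event that $S\le1-x''\lambda\sigma$.

For connected $K$, define $a(K)$ so that $K$ has $\lambda a(K)n^{v_K}$ embeddings into $P_\ell^2$. Counting translates shows that $(1-2v_K/\ell)t(K)\le a(K)\le t(K)$.
So $A:=\sum_{K\in\cT}a(K)z^K$ satisfies $\|A-T\|^2=O(\sigma^2/\ell^2)=o(\sigma)$.
Also $\pr(F\subseteq P)\le(1+O(\ell^2/n))\prod_K\lambda a(K)$, the product being over the components of $F$. For connected $F$ the probability is at least $\lambda a(F)$.
By Lemma~\ref{lem:single} and~(\ref{eq:mult}),
\begin{equation}\label{eq:rest}
\sum_{\emptyset\ne F\notin\cT}\pr(F\subseteq P)^2p^{-|F|}=O(\lambda^2+\lambda^4\sigma^4)=O(\lambda^2).
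\end{equation}
Hence $(S-1)/(\lambda\sigma)-\Psi u\to0$ in $L^2$. The coefficients of $u$ in the basis $(\zeta_K)$ decay geometrically, so the first result above shows that $\Psi u$ is asymptotically standard normal.
Thus $\pr(\mathcal E)\to1-\Phi(x'')$.

Call $P$ \emph{admissible} if $P\cap H\in\cT\cup\{\emptyset\}$. Given $H\subseteq G$, we have
$$
S\ge S':=p^{-(2\ell-3)}\,\pr_P(P\text{ is admissible and }P\setminus H\subseteq G).
$$
To estimate the moments of $S'$ we may fix the paths and relabel $H$ at random. The probability that $P\cap H\ne\emptyset$ is $O(\lambda)$.
Every $K\in\cT$ contained in $P$ is an induced subgraph of $P$, so $\pr(P\cap H=K)\ge t(K)(1-O(\lambda))$. Therefore
$$
\ex S'\ge1-O(\lambda)+(1-O(\lambda))\sum_{K\in\cT}\pr(K\subseteq P)\,t(K)p^{-|K|}\ge1+\lambda\big(\langle A,T\rangle-O(1)\big).
$$

A pair $P,P'$ of admissible paths enters $\Delta$ with weight $p^{-|P\cap P'|-|(P\cup P')\cap H|}$, and only if $P\cap P'\ne\emptyset$.
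Here $(P\cup P')\cap H=K\cup K'$, where $K\subseteq P$ and $K'\subseteq P'$ lie in $\cT\cup\{\emptyset\}$.
There are $O(\ell L)$ choices for each of $K,K'$, and $O(\ell L^4)$ pairs in which they share a vertex.
By the last assertion of Lemma~\ref{lem:single}, the average over the relabelling of $p^{-|(P\cup P')\cap H|}$, restricted to admissible pairs, is at most
$$
1+O\big(\ell L^4p+(\ell Lp)^2\big)=1+o(1/\sigma).
$$
Moreover,~(\ref{eq:rest}) gives
$$
\ex\big[p^{-|P\cap P'|}\one[P\cap P'\ne\emptyset]\big]\le\sum_{F\ne\emptyset}\pr(F\subseteq P)^2p^{-|F|}\le\lambda^2\big(\|A\|^2+O(1)\big).
$$
So $\Delta\le\lambda^2(\|A\|^2+o(\sigma))$. Apply Janson's inequality, and use that $b^2/(2d)\ge b-d/2$ for $d>0$. This yields
\begin{align*}
-\log\pr(S'\le1-x''\lambda\sigma)&\ge\langle A,T\rangle+x''\sigma-\|A\|^2/2-o(\sigma)\\
&=\sigma^2/2-\|A-T\|^2/2+x''\sigma-o(\sigma).
\end{align*}
Since $\|A-T\|^2=o(\sigma)$, this proves~(\ref{eq:goal}). \qed

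\section{Deriving Theorem~\ref{thm:square} and Corollary~\ref{cor:hit}}\label{sec:derive}

Let $p_0:=\sqrt{\ee/n}$ and $p=p_0+O(1/n)$. By Stirling's formula,
$$
\log(n!\,p^{2n})=2n(p-p_0)/p_0+O(\log n).
$$
Also $1/p=1/p_0+O(1)$. So the value of $p$ in Theorem~\ref{thm:square} satisfies~(\ref{eq:window}), and the theorem follows.

For Corollary~\ref{cor:hit}, give the edges of $K_n$ independent uniform labels in $[0,1]$ and add them in increasing order. Let $p^*$ be the $M_n$th smallest label.
By Theorem~\ref{thm:square}, the variable $(Np^*-N(p_0+\beta/(4n)))/n^{3/4}$ is asymptotically normal with mean $0$ and variance $\sqrt{\ee}\,\beta/16$.
The order of the edges, and hence $M_n$, is independent of the set of labels. Also $M_n/(Np_0)\to1$ in probability.
So conditionally on $M_n$, the central limit theorem for order statistics shows that $(Np^*-M_n)/n^{3/4}$ is asymptotically normal with mean $0$ and variance $\sqrt{\ee}/2$.
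Dividing the characteristic functions, we find that $(M_n-N(p_0+\beta/(4n)))/n^{3/4}$ is asymptotically normal with mean $0$ and variance $\sqrt{\ee}\,(\beta-8)/16$. \qed

\end{document}
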